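\documentclass[11pt]{article}
\usepackage{amssymb, amsthm, amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\ep}{\varepsilon}

\title{Affability of equivalence relations \\
exhausted by compact subrelations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a minimal \'etale equivalence relation on a Cantor set
is affable if and only if it has an invariant probability measure
and is an increasing union of compact subequivalence relations.
In particular, every free minimal Cantor action of a countable nilpotent
or polycyclic group, and every minimal Cantor action of a countable
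abelian group, is orbit equivalent to a $\Z$-action.
\end{abstract}

\section{Introduction}

This paper concerns the orbit structure of
minimal \'etale equivalence relations on a Cantor set.
The basic examples come from free minimal actions of countable groups
and from spaces of aperiodic tilings.
Two relations are orbit equivalent if some homeomorphism carries
the classes of one onto the classes of the other.
The best understood \'etale relations are the AF relations, that is,
the increasing unions of compact open subequivalence relations.
Relations orbit equivalent to these are called affable \cite{GPS2}.
By the work of Giordano, Putnam and Skau \cite{GPS1},
minimal affable relations are orbit equivalent to $\Z$-actions
and are classified by their invariant measures.
The problem is to recognize them.
A well-known conjecture predicts that every free minimal Cantor action
of a countable amenable group is affable.

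Matui \cite{M1} proved affability for substitution tilings of the plane
by polygons, under three conditions on their edges.
Giordano, Matui, Putnam and Skau then proved it
for all minimal actions of $\Z^2$ \cite{GMPS2} and of $\Z^d$ \cite{GMPS3}.
In view of \cite{SW}, this covers the usual tiling spaces of $\R^d$;
see also \cite{AGL}.
These proofs find a large AF subrelation
and restore the missing pairs by repeated use of
an absorption theorem \cite{GPS2,GMPS1,M2}.
The strongest one, due to Matui \cite{M2} and reproved in \cite{Me},
allows one to enlarge a minimal AF relation $S$ on a closed null set $Y$.
It requires that $S|Y$ be \'etale,
and that the new relation on $Y$ be an AF \'etale extension of $S|Y$.
Arranging this takes fine control of Euclidean geometry.

For other groups, several weaker statements are known.
Gao and Jackson \cite{GJ}, for abelian groups,
and Schneider and Seward \cite{SS}, for locally nilpotent groups,
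embedded free actions continuously into tail equivalence.
The latter authors were motivated by the affability problem,
which they left open.
Conley, Jackson, Marks, Seward and Tucker-Drob \cite{CJMST} obtained
hyperfiniteness and finite dynamic asymptotic dimension
for free actions of many solvable groups.
Recently Glasner and Liu \cite{GL} showed that a minimal Cantor action of
an amenable group has the same invariant measures
as some minimal homeomorphism,
and Elek and Tim\'ar \cite{ET} showed that minimal amenable
\'etale relations with an invariant measure are almost finite.
None of these results produces an orbit equivalence.
As far as we know, the conjecture was open
even for the Heisenberg group and for $\bigoplus_\N\Z$.

We determine exactly which minimal \'etale relations are affable.
Our main result, Theorem \ref{main}, says that
\emph{a minimal \'etale equivalence relation on a Cantor set is affable
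if and only if it has an invariant probability measure and
is an increasing union of compact subequivalence relations.}
Thus, in the presence of an invariant measure,
one passes from AF to affable by deleting the word ``open''.
The second condition holds for every increasing union of open subrelations
of finite dynamic asymptotic dimension.
This proves the conjecture for
all virtually polycyclic groups, all countable locally nilpotent groups,
all solvable subgroups of $GL_n(\Q)$ and the lamplighter group
(Corollary \ref{groups}).
It also shows that every minimal \'etale relation of polynomial growth
is affable (Corollary \ref{growth}).
We do not settle the conjecture for all amenable groups.
We show that it is equivalent to hyperfiniteness
with $\sigma$-compact finite subrelations in place of Borel ones.

The new tool is an absorption theorem with no \'etale hypothesis,
whose condition is necessary as well as sufficient (Theorem \ref{absorption}).
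It rests on the fact that a minimal AF relation can be split
along an \emph{arbitrary} closed null set $Y$,
so that no two points of $Y$ remain equivalent (Proposition \ref{split}).
After such a splitting there are no topologies on relations on $Y$
left to match, and the method of \cite{GPS2,M2},
which shifts infinitely many copies of $Y$, applies.
All the missing pairs are then restored in one step,
with no analysis of the shape of the boundaries.

\section{Preliminaries}

Throughout, $X$ is a Cantor set with a fixed metric.
We write $\Delta_Y$ for the diagonal of $Y\times Y$, and $\Delta=\Delta_X$.
For $K,L\subset X\times X$ and $A\subset X$ we put $K|A=K\cap(A\times A)$,
\[ K[A]=\{y:(x,y)\in K\text{ for some }x\in A\}, \qquad K[x]=K[\{x\}], \]
\[ KL=\{(x,z):(x,y)\in K\text{ and }(y,z)\in L\text{ for some }y\}. \]
Powers $K^n$ refer to this product, with $K^0=\Delta$.
The equivalence relation on $X$ generated by $K$ and $L$
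is denoted by $K\vee L$.
Subequivalence relations always contain $\Delta$.
A relation is minimal if all its classes are dense.

An equivalence relation $R$ on $X$ is \'etale if it carries
a second countable, locally compact, Hausdorff groupoid topology
for which the two projections to $X$ are local homeomorphisms.
We recall some standard facts from \cite[Sections 2 and 3]{GPS2}.
The diagonal is compact and open in $R$.
Products of compact subsets of $R$ are compact,
and products of open subsets are open.
A compact set $K\subset R$ is closed in $X\times X$,
and $\lvert K[x]\rvert$ is bounded in $x$.
The homeomorphisms of $X$ whose graphs are compact open subsets of $R$
form a countable group $[[R]]$, and these graphs cover $R$.

If $L\subset R$ is compact open and $\gamma,\gamma'\in[[R]]$,
then $\{x:(\gamma(x),\gamma'(x))\in L\}$ is clopen.
Every compact $K\subset R$ is covered by finitely many graphs.
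Consequently, a condition on $(x,y)\in K$ defines a clopen subset of $K$
if it can be decided by inspecting the finite set $K'[x]$,
for a fixed compact $K'\supset K$, together with the restrictions to it
of finitely many clopen subsets of $X$ and compact open subsets of $R$.
We call such a condition local.

A compact open subequivalence relation $O\subset R$ is called a CEER.
It has a selector, by which we mean a map $r:X\to X$
whose graph is clopen in $O$ and which is constant on each $O$-class.
A Borel probability measure $\mu$ is $R$-invariant
if it is $[[R]]$-invariant.
Such a measure is preserved by every Borel bijection with graph in $R$,
so this notion depends only on the set $R$.
For an invariant $\mu$, a CEER $O$ and a Borel set $B$, we have
\begin{equation}\label{average}
\mu(B)=\int_X\frac{\lvert O[x]\cap B\rvert}{\lvert O[x]\rvert}\,d\mu(x).
\end{equation}
\bigskip

An \'etale relation $S$ is AF if it is an increasing union of CEERs.
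By \cite[Theorem 3.9]{GPS2}, we may then identify $X$ with
the path space of a Bratteli diagram and $S$ with tail equivalence.
Let $S_n$ consist of the pairs of paths which agree after the $n$-th edge,
so that $S_0=\Delta$.
Telescoping the diagram replaces $(S_n)_n$ by a subsequence.
An AF relation has an invariant probability measure, namely
any weak$^*$ limit point of uniform measures on $S_n$-classes as $n\to\infty$.
If $S$ is minimal, then the diagram is simple,
and each nonempty clopen set meets every $S_n$-class when $n$ is large.

\begin{thm}[{\cite[Theorems 2.2 and 2.3]{GPS1}}]\label{GPS}
A minimal equivalence relation on a Cantor set is affable
if and only if it is orbit equivalent to a minimal $\Z$-action.
Two such relations are orbit equivalent if and only if
some homeomorphism carries the invariant probability measures of one
onto those of the other.
\end{thm}

A closed set $Y\subset X$ is $S$-thin
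if $\mu(Y)=0$ for every $S$-invariant probability measure $\mu$.

\begin{lem}\label{thin}
Let $S$ be AF, let $Y$ be a closed $S$-thin set and let $\ep>0$.
There is a clopen set $U\supset Y$ such that, for all large $n$,
every $S_n$-class $C$ satisfies $\lvert C\cap U\rvert<\ep\lvert C\rvert$.
\end{lem}
\begin{proof}
Take clopen sets $U_n$ decreasing to $Y$.
An inequality of this kind passes from $S_n$-classes to $S_{n+1}$-classes.
So, if the lemma fails, then for every $n$ there is an $S_n$-class $C_n$
with $\lvert C_n\cap U_n\rvert\geq\ep\lvert C_n\rvert$.
A limit point $\mu$ of the uniform measures on the $C_n$ is $S$-invariant
and satisfies $\mu(U_k)\geq\ep$ for all $k$.
Hence $\mu(Y)\geq\ep$, a contradiction.
\end{proof}

\begin{lem}\label{extension}
Let $S$ be a minimal AF relation on $X$, and let $Y,Z$ be closed sets
with $S|Y=\Delta_Y$ and $S|Z=\Delta_Z$.
Every homeomorphism $h:Y\to Z$ extends to a homeomorphism $H$ of $X$
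such that $(H\times H)(S)=S$.
\end{lem}
\begin{proof}
We use \cite[Lemma 4.15]{GPS2}, which says the following.
If $Y$ and $Z$ are closed thin sets for a minimal AF relation $S$,
and $S|Y$ and $S|Z$ are \'etale in the relative topology,
then every homeomorphism $Y\to Z$ inducing an isomorphism $S|Y\to S|Z$
extends to a homeomorphism of $X$ inducing an automorphism of $S$.
In our case both restrictions are diagonals,
so they are \'etale and $h$ induces an isomorphism.
The sets $Y$ and $Z$ are thin by \eqref{average},
because $\min_x\lvert S_n[x]\rvert\to\infty$.
\end{proof}

Let $Q$ be an equivalence relation on a compact metrizable space $Y$.
We call $Q$ \emph{tail embeddable} if there are finite sets $A_n$ and
a continuous injection $c=(c_n)_n:Y\to\prod_{n\geq1}A_n$ such that
\[ (x,y)\in Q\iff c_n(x)=c_n(y)\text{ for all large }n. \]
This is the same as having a continuous embedding
into the relation $E_0$ of descriptive set theory.
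No topology on $Q$ is involved.
The property is invariant under orbit equivalence
and passes to restrictions to closed sets.
AF relations have it, since we may take for $A_n$
the $n$-th edge set of a Bratteli diagram.
Hence every affable relation is tail embeddable.

An \'etale relation $R$ is almost finite \cite{M3} if,
for every compact $K\subset R$ and $\ep>0$, there is a CEER
all of whose classes $C$ satisfy
$\lvert K[C]\setminus C\rvert<\ep\lvert C\rvert$.
It is topologically amenable if, for every such $K$ and $\ep$,
there is a continuous compactly supported function $p:R\to[0,1]$
with $\sum_zp(x,z)=1$ for all $x\in X$ and
$\sum_z\lvert p(x,z)-p(y,z)\rvert<\ep$ for all $(x,y)\in K$.

\begin{thm}[{\cite[Theorem 1]{ET}}]\label{ET}
A minimal, topologically amenable, \'etale equivalence relation
on a Cantor set which has an invariant probability measure
is almost finite.
\end{thm}

This recent result is used once, in the proof of Theorem \ref{main}.
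It is not needed for relations already known to be almost finite,
and in particular not for Corollary \ref{groups}.

\section{Compact subequivalence relations}

In this section $R$ is an \'etale equivalence relation on $X$,
not necessarily minimal.

\begin{lem}\label{enlarge}
Let $K\subset R$ be compact, and suppose that
the equivalence relation generated by $K$ has finite classes.
Then this relation is compact and is contained in a CEER.
\end{lem}
\begin{proof}
We may assume that $K$ is symmetric and contains $\Delta$.
Choose symmetric compact open sets $N_1\supset N_2\supset\cdots$ in $R$
with intersection $K$.
We claim that, for some $m$, there are no distinct points $x_0,\dots,x_m$
with $(x_{i-1},x_i)\in N_m$ for $i=1,\dots,m$.

Suppose that such points $x^m_0,\dots,x^m_m$ exist for every $m$.
Along a subsequence, $x^m_i$ converges to a point $x_i$ for each $i$.
Every $N_k$ is closed in $X\times X$, so $(x_{i-1},x_i)\in K$.
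For $i<j\leq m$, the pair $(x^m_i,x^m_j)$ lies in $N_1^{j-i}\setminus\Delta$,
which is compact because $\Delta$ is open in $R$.
Hence $x_i\neq x_j$.
This gives an infinite class, and the claim follows.

For $m$ as in the claim, $K$ generates the compact relation $K^m$,
and $N_m$ generates the compact open relation $N_m^m$.
\end{proof}

The coding in the implication (3)$\Rightarrow$(4) below is of the kind
used for continuous embeddings into $E_0$ in \cite{BJ,GJ}.

\begin{prop}\label{equivalent}
The following are equivalent.
\begin{enumerate}
\item[(1)] $R$ is an increasing union of equivalence relations which have
finite classes and are $\sigma$-compact subsets of $X\times X$.
\item[(2)] $R$ is an increasing union of compact subequivalence relations.
\item[(3)] There are CEERs $O_n\subset R$, $n\in\N$, such that
each element of $R$ belongs to $O_n$ for all large $n$.
\item[(4)] $R$ is tail embeddable.
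\end{enumerate}
\end{prop}
\begin{proof}
(1)$\Rightarrow$(2).
Let $R=\bigcup_nE_n$ be as in (1), and write $E_n=\bigcup_jF_{n,j}$
with $F_{n,j}$ closed in $X\times X$.
Let $L_n$ be compact subsets of $R$ increasing to $R$.
The sets
\[ K_n=L_n\cap\bigcup_{m,j\leq n}F_{m,j} \]
are compact in $R$ and increase to $R$.
Since $K_n\subset E_n$,
the relation generated by $K_n$ is compact by Lemma \ref{enlarge}.

(2)$\Rightarrow$(3).
A compact subequivalence relation has finite classes,
so Lemma \ref{enlarge} places it inside a CEER.

(3)$\Rightarrow$(4).
Put $O_0=\Delta$ and let $r_n$ be a selector for $O_n$.
Fix an enumeration of $[[R]]$.
For $n\geq1$, let $\sigma_n(x)$ be the first element of $[[R]]$
which sends $r_n(x)$ to $r_{n-1}(x)$.
The map $x\mapsto(r_n(x),r_{n-1}(x))$ is continuous into $R$,
and the graphs of elements of $[[R]]$ are clopen in $R$.
Hence $\sigma_n$ is locally constant, with finite range $\Sigma_n$.
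Choose a finite clopen partition ${\cal P}_n$ of $X$ such that
$\gamma(A)$ has diameter less than $1/n$ whenever $A\in{\cal P}_n$,
$0\leq m<n$ and $\gamma\in\Sigma_{m+1}\cdots\Sigma_n$.
Let $c_n(x)$ be the pair consisting of $\sigma_n(x)$ and
the member of ${\cal P}_n$ containing $r_n(x)$.
Then $c_n$ is locally constant.

If $(x,y)\in R$, then $r_n(x)=r_n(y)$ for all large $n$,
so $c_n(x)=c_n(y)$ for all large $n$.
Conversely, suppose that $c_n(x)=c_n(y)$ for all $n>m$.
For such $n$, the element $\sigma_{m+1}(x)\cdots\sigma_n(x)$
sends $r_n(x)$ to $r_m(x)$ and $r_n(y)$ to $r_m(y)$.
So $r_m(x)$ and $r_m(y)$ are within $1/n$ of each other.
Letting $n\to\infty$, we get $(x,y)\in O_m$.
The case $m=0$ shows that $(c_n)_n$ is injective.

(4)$\Rightarrow$(1).
The relations $\{(x,y):c_k(x)=c_k(y)\text{ for all }k>n\}$
are closed in $X\times X$, have finite classes and increase to $R$.
\end{proof}

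\begin{lem}\label{amenable}
If $R$ is tail embeddable, then it is topologically amenable.
\end{lem}
\begin{proof}
Take $O_n$ as in Proposition \ref{equivalent} (3).
Put $p_n(x,z)=\lvert O_n[x]\rvert^{-1}$ for $(x,z)\in O_n$
and $p_n(x,z)=0$ otherwise.
Let $K\subset R$ be compact and let $\ep>0$.
The indicator functions $\varphi_n$ of $K\setminus O_n$
are continuous on $K$ and tend to zero pointwise.
By dominated convergence they tend to zero weakly in $C(K)$.
Mazur's theorem gives a finite convex combination
with $\sum_n\lambda_n\varphi_n<\ep/2$ on $K$.
The function $p=\sum_n\lambda_np_n$ is as required, because
$\sum_z\lvert p_n(x,z)-p_n(y,z)\rvert=2\varphi_n(x,y)$ for $(x,y)\in K$.
\end{proof}

We next give a way of verifying these conditions.
The relation $R$ has dynamic asymptotic dimension less than $d$ if,
for every compact open $K\subset R$, there is a partition of $X$ into
clopen sets $U_1,\dots,U_d$ such that
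each $K|U_i$ generates a relation with finite classes.
This agrees with the definition in \cite{GWY} by Lemma \ref{enlarge},
since a finite open cover of $X$ can be shrunk to a clopen partition.

The next proposition is a clopen form of the union theorem
\cite[Theorem 1.10]{CJMST}.
The strategy of correcting partitions from large scales down to small ones
comes from that paper and from \cite{GJ}.
We give a complete proof in our setting.

\begin{prop}\label{dad}
Suppose that $R$ is an increasing union of open subequivalence relations
$R_m$, each of finite dynamic asymptotic dimension.
Then $R$ is tail embeddable.
\end{prop}
\begin{proof}
Let the dimension of $R_m$ be less than $d_m$, and put $\ell_m=2d_{m+1}+3$.
Fix compact sets $L_m\subset R_m$ whose union is $R$.
We first choose symmetric compact open sets
$\Delta\subset K_1\subset K_2\subset\cdots$ with $L_m\subset K_m\subset R_m$.

Suppose that $K_m$ has been chosen.
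Let $\rho_m(x,y)$ be the least $t\geq0$ with $(x,y)\in K_m^t$,
or $\infty$ if there is none.
Let $U_1,\dots,U_{d_m}$ be a clopen partition given by
the dimension bound for $K_m^{2\ell_m}$.
The classes in $U_i$ of the relation generated by $K_m^{2\ell_m}|U_i$,
for $i=1,\dots,d_m$, will be called $m$-blocks.
They partition $X$.
By Lemma \ref{enlarge} they have bounded cardinality,
and hence bounded $\rho_m$-diameter.
For an $m$-block $V$, put $V^*=\{x:\rho_m(x,V)\leq\ell_m\}$.
Distinct blocks in the same $U_i$ are more than $2\ell_m$ apart,
which gives the following.
\begin{enumerate}
\item[(B1)] Each point lies in $V^*$ for at most $d_m$ of the $m$-blocks $V$.
\end{enumerate}
By including a high power of $K_m$ in $K_{m+1}$, we also arrange the following.
\begin{enumerate}
\item[(B2)] If $V$ is an $m$-block and $x\in V^*$, then $V^*\subset K_{m+1}[x]$.
\end{enumerate}

Say that an equivalence relation cuts a set
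if the set is not contained in a single class.
We construct CEERs $O_{n,m}\subset R$, for $n\geq1$ and $1\leq m\leq n+1$,
with the following property.
\begin{enumerate}
\item[(B3)] For each $x$, there are at most $d_m$ integers $k\in[m,n]$
such that $O_{k,m}$ cuts $K_m[x]$.
\end{enumerate}
We use induction on $n$ and, for fixed $n$, downward induction on $m$.
Put $O_{n,n+1}=\Delta$; here (B3) is vacuous.

Let $m\leq n$.
For $k\in[m,n]$, call an $m$-block $V$ $k$-active if $O_{k,m+1}$ cuts $V^*$.
By (B2) and by (B3) for $(n,m+1)$,
a block is $k$-active for at most $d_{m+1}+1$ values of $k\in[m,n]$.
If $k$ is the $t$-th smallest of these values, put
\[ V(k)=\{x:\rho_m(x,V)\leq2t\}. \]
This set does not depend on $n\geq k$.
Since $2t+1\leq\ell_m$, we have
\begin{equation}\label{near}
K_m[x]\cap V(k)\neq\emptyset\ \Longrightarrow\ x\in V^*.
\end{equation}
Let $I(x)$ be the set of $n$-active $m$-blocks $V$ with $x\in V(n)$.
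We define $(x,y)\in O_{n,m}$ to mean that either $I(x)=I(y)\neq\emptyset$,
or $I(x)=I(y)=\emptyset$ and $(x,y)\in O_{n,m+1}$.
This is an equivalence relation.
By (B2) it lies in the compact open set $K_{m+1}\cup O_{n,m+1}$.
Membership is a local condition, because blocks have bounded diameter.
So $O_{n,m}$ is a CEER.

To check (B3), suppose that $O_{k,m}$ cuts $K_m[x]$, where $k\in[m,n]$.
We claim that $K_m[x]$ meets both $V(k)$ and its complement
for some $k$-active block $V$.
If not, the definition of $O_{k,m}$ shows that
$K_m[x]$ misses every $V(k)$ and is cut by $O_{k,m+1}$.
But then the block $V$ containing $x$ is $k$-active and $x\in V(k)$,
which is absurd.
For $V$ as in the claim, we have $x\in V^*$ and $\rho_m(x,V)\in\{2t,2t+1\}$,
where $t$ is the number used to define $V(k)$.
So $x$ and $V$ determine $t$, and hence $k$.
Now (B3) follows from (B1).

We finish by showing that the CEERs $O_{n,1}$ satisfy
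Proposition \ref{equivalent} (3).
Let $(x,y)\in R$, choose $m$ with $(x,y)\in K_m$,
and put $D_j=K_j[x]\cup K_j[y]$.
By (B3), for all but at most $2d_m$ integers $n\geq m$,
the relation $O_{n,m}$ cuts neither $K_m[x]$ nor $K_m[y]$.
As these two sets intersect, it does not cut $D_m$.
Fix such an $n$, and suppose that $O_{n,j+1}$ does not cut $D_{j+1}$,
where $1\leq j<m$.
By (B2), no $j$-block $V$ with $x\in V^*$ or $y\in V^*$ is $n$-active.
By \eqref{near}, $D_j$ misses $V(n)$ for every $n$-active $j$-block $V$.
Hence $O_{n,j}$ agrees with $O_{n,j+1}$ on $D_j$ and does not cut it.
Descending to $j=1$, we obtain $(x,y)\in O_{n,1}$.
\end{proof}

\section{Splitting along a thin set}

Let $S$ be a minimal AF relation on $X$
and let $Y$ be a nonempty closed $S$-thin set.
Our aim is to divide each $S$-class meeting $Y$ into dense pieces,
each containing exactly one point of $Y$,
while leaving the other classes intact.
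When $S|Y$ is \'etale, this is a case of the splitting theorem of \cite{M2}.
We make no assumption on $S|Y$.

We telescope the Bratteli diagram of $S$ and choose
clopen sets $U_1\supset U_2\supset\cdots$ with intersection $Y$,
so that the following hold for every $n\geq1$.
\begin{enumerate}
\item[(U1)] Membership of a path in $U_n$ depends only on its first $n$ edges.
\item[(U2)] Every $S_n$-class $C$ contains at least $\lvert C\cap U_n\rvert$
classes of $S_{n-1}$ which are disjoint from $U_n$.
\end{enumerate}
This is done by induction, starting from $S_0=\Delta$ and $U_0=X$.
Let $M$ be the largest cardinality of an $S_{n-1}$-class.
By Lemma \ref{thin} we can choose a clopen set $U_n$
with $Y\subset U_n\subset U_{n-1}$, lying within distance $1/n$ of $Y$,
and then the next level of the diagram, so that (U1) holds and
$\lvert C\cap U_n\rvert<\lvert C\rvert/(2M)$ for every $S_n$-class $C$.
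Then $C$ contains more than $2\lvert C\cap U_n\rvert$ classes of $S_{n-1}$,
and at most $\lvert C\cap U_n\rvert$ of them meet $U_n$.
This gives (U2).

We define a map $g_n:X\to X$ on each $S_n$-class $C$ separately.
If $C\cap U_n=\emptyset$, then $g_n$ sends all of $C$ to one point of $C$.

Suppose that $C\cap U_n\neq\emptyset$.
Consider the classes of $S_0,S_1,\dots,S_{n-1}$
which are contained in $C\setminus U_n$,
and call those which are maximal under inclusion the gaps of $C$.
Any two classes are nested or disjoint,
so the gaps partition $C\setminus U_n$.
For a gap $D$, let $k<n$ be the largest integer
such that $D$ is an $S_k$-class, and put $D^+=S_{k+1}[D]$.
The set $D^+$ meets $U_n$, either because it equals $C$
or by the maximality of $D$.
We let $g_n$ fix each point of $C\cap U_n$
and send each gap $D$ to a single point of $D^+\cap U_n$.
Every $S_{n-1}$-class in $C\setminus U_n$ is a gap with $D^+=C$.
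By (U2), we can make our choices so that
each point of $C\cap U_n$ is the image of at least one gap of this kind.

An $S_n$-class is a copy of the set of finite paths
ending at some vertex of level $n$.
By (U1), we can make the same choices for all classes
belonging to the same vertex.
Then $g_n$ changes only the first $n$ edges of a path,
by a rule which depends only on those edges.

\begin{lem}\label{gn}
Let $E$ be an $S_k$-class and let $n\geq1$.
\begin{enumerate}
\item[(1)] If $n\leq k$, then $g_n(E)\subset E$.
\item[(2)] If $n\geq k$ and $E\cap U_n\neq\emptyset$,
then $g_n(E)\subset E\cap U_n$.
\item[(3)] If $n\geq k$ and $E\cap U_n=\emptyset$,
then $g_n$ is constant on $E$.
\item[(4)] Every nonempty fiber of $g_n$ contains an $S_{n-1}$-class.
\end{enumerate}
\end{lem}
\begin{proof}
Assertions (1) and (4) are built into the construction.
In (3), either the $S_n$-class containing $E$ misses $U_n$,
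or $E$ lies in a gap.
For (2), let $x\in E\setminus U_n$ and let $D$ be the gap containing $x$.
Since $E$ meets $U_n$, the gap $D$ is a proper subset of $E$.
So $D$ is an $S_j$-class only for $j<k$, and therefore $D^+\subset E$.
Thus $g_n(x)\in E\cap U_n$.
The points of $E\cap U_n$ are fixed.
\end{proof}

Put $f_0=\id$ and $f_n=g_n\circ f_{n-1}$, and define
\[ S'_n=\{(x,y)\in X\times X:f_n(x)=f_n(y)\}, \qquad S'=\bigcup_nS'_n. \]
Like $g_n$, the map $f_n$ changes only the first $n$ edges,
by a rule depending only on them.
Hence $S'_n$ is a clopen subequivalence relation of $S_n$.
Since $S'_n\subset S'_{n+1}$, the relation $S'$ is an open AF subrelation of $S$.

\begin{prop}\label{split}
Let $S$ be a minimal AF relation on $X$ and let $Y$ be a closed $S$-thin set.
There is an open, minimal, AF subequivalence relation $S'\subset S$ such that
\[ S'|Y=\Delta_Y\quad\text{and}\quad S=S'\vee(S|Y). \]
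\end{prop}
\begin{proof}
We may assume $Y\neq\emptyset$, and we take $S'$ as above.
Every $f_n$ fixes $Y$ pointwise, so $S'|Y=\Delta_Y$.

Let $x\in X$.
By Lemma \ref{gn} (4), the set $g_n^{-1}(f_n(x))$ contains
an $S_{n-1}$-class $D$.
Since $f_{n-1}(D)\subset D$, we have $D\subset S'_n[x]$.
Thus $S'[x]$ contains an $S_{n-1}$-class for every $n$, and so it is dense.

It remains to show that each $S_k$-class $E$, for $k\geq1$,
lies in one class of $S'\vee(S|Y)$.
Since $E$ is finite, $E\cap U_n=E\cap Y$ for all large $n$.

Suppose that $E\cap Y=\emptyset$,
and let $n\geq k$ be least with $E\cap U_n=\emptyset$.
Lemma \ref{gn} (1) and (2) give $f_{n-1}(E)\subset E$.
By Lemma \ref{gn} (3), $f_n$ is constant on $E$.
So $E$ lies in one $S'$-class.

Suppose that $E\cap Y\neq\emptyset$,
and take $n\geq k$ with $E\cap U_n=E\cap Y$.
Lemma \ref{gn} (1) and (2) give $f_n(E)\subset E\cap Y$.
For $x\in E$ we then have $f_n(f_n(x))=f_n(x)$, so $(x,f_n(x))\in S'$.
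Any two points of $E\cap Y$ are related by $S|Y$, and the assertion follows.
\end{proof}

\section{Absorption}

The idea of placing infinitely many copies of a relation
inside a minimal AF relation and then shifting them
is taken from \cite{GPS2,GMPS1,M2}.
The first two lemmas provide the copies.

\begin{lem}\label{embed}
Let $S$ be a minimal AF relation on $X$, and let $Q$ be
a tail embeddable relation on a compact metrizable space $W$.
There is a continuous injection $\iota:W\to X$ such that
$\iota(W)$ is $S$-thin and $(\iota\times\iota)(Q)=S|\iota(W)$.
\end{lem}
\begin{proof}
It is enough to treat tail equivalence on $W=\prod_nA_n$.
The diagram of $S$ is simple and has infinitely many infinite paths.
So we can telescope it until each vertex of level $n-1$ is joined to
each vertex of level $n$ by at least $2\lvert A_n\rvert$ edges.
Choose a vertex $v_n$ in each level,
and identify $A_n$ with a set of edges from $v_{n-1}$ to $v_n$.
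Then $W$ becomes a closed subset of $X$ on which $S$ is tail equivalence.
An $S_n$-class which meets $W$ has
$\lvert A_1\rvert\cdots\lvert A_n\rvert$ points in $W$,
and at least $2^n$ times as many points in all.
By \eqref{average}, $W$ is thin.
\end{proof}

Let $Q$ be an equivalence relation on a nonempty compact metrizable space $Y$.
Let
\[ W=(Y\times\{0,1,2,\dots\})\cup\{\infty\} \]
be the one-point compactification.
For $k=0,1$, define an equivalence relation on $W$ by
\[ Q_k=\Delta_W\cup\{((x,j),(y,j)):(x,y)\in Q,\ j\geq k\}. \]

\begin{lem}\label{copies}
If $Q$ is tail embeddable, then so is $Q_1$.
\end{lem}
\begin{proof}
Let $(c_n)_n$ be an embedding for $Q$, and put $\bar c_n=(c_1,\dots,c_n)$.
Take a new symbol $*$, and define $c'_n(\infty)=*$ and
\[ c'_n(y,j)=\begin{cases}
(j,\bar c_n(y)) & j=0\text{ or }j=n \\
(j,c_n(y)) & 0<j<n \\
* & j>n. \end{cases} \]
Each $c'_n$ is locally constant on $W$, and together they separate points.
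If the codes of two distinct points agree eventually,
then the points have the form $(x,j)$ and $(y,j)$.
For $j=0$, eventual agreement means $x=y$.
For $j\geq1$, it means $(x,y)\in Q$.
\end{proof}

\begin{thm}\label{absorption}
Let $S$ be a minimal AF relation on $X$, let $Y$ be a closed $S$-thin set,
and let $Q$ be any equivalence relation on $Y$ containing $S|Y$.
The following are equivalent.
\begin{enumerate}
\item[(1)] $Q$ is tail embeddable.
\item[(2)] $S\vee Q$ is orbit equivalent to $S$.
\item[(3)] $S\vee Q$ is affable.
\end{enumerate}
\end{thm}
\begin{proof}
Clearly (2) implies (3).
Since $Q\supset S|Y$, we have $(S\vee Q)|Y=Q$, and so (3) implies (1).
We assume (1) and $Y\neq\emptyset$, and prove (2).

Suppose first that $S|Y=\Delta_Y$.
Lemmas \ref{embed} and \ref{copies} give an embedding $\iota$
of $(W,Q_1)$ into $(X,S)$ with thin image.
The restriction of $S$ to $\iota(Y\times\{0\})$ is the diagonal.
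By Lemma \ref{extension}, the map $\iota(y,0)\mapsto y$ extends to
a homeomorphism of $X$ which preserves $S$, and hence preserves thinness.
Composing $\iota$ with it, we may assume that
$W$ is a closed $S$-thin subset of $X$, that $S|W=Q_1$,
and that $(y,0)=y$ for all $y\in Y$.

Apply Proposition \ref{split} to $S$ and $W$.
We obtain a minimal AF relation $S'$ with $S'|W=\Delta_W$ and
\[ S=S'\vee Q_1, \qquad S\vee Q=S'\vee Q_0. \]
Define $h(y,j)=(y,j+1)$ and $h(\infty)=\infty$.
This is a homeomorphism from $W$ onto the closed set $W\setminus Y$,
and $h\times h$ carries $Q_0\setminus\Delta_W$ onto $Q_1\setminus\Delta_W$.
By Lemma \ref{extension} applied to $S'$,
it extends to a homeomorphism $H$ of $X$ preserving $S'$.
Therefore
\[ (H\times H)(S\vee Q)=(H\times H)(S'\vee Q_0)=S'\vee Q_1=S. \]

In the general case, apply Proposition \ref{split} to $S$ and $Y$.
We obtain a minimal AF relation $T$ with $T|Y=\Delta_Y$ and
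\[ S=T\vee(S|Y), \qquad S\vee Q=T\vee Q. \]
The set $Y$ is $T$-thin, as in the proof of Lemma \ref{extension}.
Both $S|Y$ and $Q$ are tail embeddable.
By the case already treated,
$S$ and $S\vee Q$ are both orbit equivalent to $T$.
\end{proof}

\section{Affability}

Let $R$ be an \'etale equivalence relation on $X$,
and let $\gamma_1,\gamma_2,\dots$ enumerate $[[R]]$.
We call an open AF subequivalence relation $S\subset R$ \emph{large}
if it is minimal and the set $\{x:S[x]\neq R[x]\}$ is null
for every $S$-invariant probability measure.
This set is the union of the closed sets
\[ Y_i=\{x\in X:(x,\gamma_i(x))\notin S\}. \]
Subrelations of this kind were constructed for $\Z^d$-actions
by Forrest \cite{F} and were used by Phillips \cite{Ph}.

\begin{lem}\label{large}
If $R$ is minimal and almost finite, then it has a large AF subrelation.
\end{lem}
\begin{proof}
We first show that the CEER in the definition of almost finiteness
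can be chosen to contain a given CEER $T$.
Let $K\subset R$ be compact.
Let $r$ be a selector for $T$,
and let $M$ be the largest cardinality of a $T$-class.
Put $L=T\cup TK$, and take a CEER $O$ whose classes satisfy
$\lvert L[C]\setminus C\rvert<\delta\lvert C\rvert$, where $0<\delta<1/M$.
Then
\[ T'=\{(x,y):(r(x),r(y))\in O\} \]
is a CEER containing $T$.
Each of its classes has the form $C'=r^{-1}(C)\subset T[C]$
for an $O$-class $C$.
If $x\in C\setminus C'$, then $r(x)\in T[C]\setminus C$.
Hence $\lvert C\setminus C'\rvert\leq M\delta\lvert C\rvert$.
Since $K[C']\setminus C'\subset(L[C]\setminus C)\cup(C\setminus C')$, we get
\[ \lvert K[C']\setminus C'\rvert
\leq\frac{(M+1)\delta}{1-M\delta}\lvert C'\rvert, \]
and the constant tends to zero with $\delta$.

We can therefore choose CEERs $T_1\subset T_2\subset\cdots$ such that
$\lvert\gamma_i(C)\setminus C\rvert<\lvert C\rvert/n^2$
for all $i\leq n$ and all $T_n$-classes $C$.
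Their union $S$ is an open AF subrelation of $R$.
The set
\[ B_n=\{x:(x,\gamma_i(x))\notin T_n\text{ for some }i\leq n\} \]
satisfies $\lvert C\cap B_n\rvert<\lvert C\rvert/n$ for every $T_n$-class $C$.
Since $Y_i\subset B_n$ for $n\geq i$,
each $Y_i$ is $S$-thin by \eqref{average}.

Let $V$ be a nonempty clopen set.
As $R$ is minimal, $X=\bigcup_{i\leq n}\gamma_i^{-1}(V)$ for some $n$.
Every $T_n$-class contains a point $x\notin B_n$.
It then contains $\gamma_1(x),\dots,\gamma_n(x)$, and so it meets $V$.
Hence $S$ is minimal.
\end{proof}

\begin{prop}\label{onestep}
If $R$ is tail embeddable and $S\subset R$ is a large AF subrelation,
then $R$ is orbit equivalent to $S$.
In particular, every minimal, almost finite, tail embeddable
\'etale relation on $X$ is affable.
\end{prop}
\begin{proof}
Fix $x_0\in X$ and clopen neighborhoods $V_i$ of $x_0$
whose diameters tend to zero.
Since $S$ is minimal, there is a map $\pi_i:X\to V_i$ which agrees with
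an element of $[[S]]$ on each piece of a finite clopen partition.
It need not be injective.
The set $\pi_i(Y_i)$ is compact.
It is $S$-thin, because it is covered by
finitely many images of $Y_i$ under elements of $[[S]]$.
Points are $S$-thin as well, so
\[ Y=\{x_0\}\cup\bigcup_i\pi_i(Y_i) \]
is closed and $S$-thin.

Let $(x,y)\in R\setminus S$, and write $y=\gamma_i(x)$ and $x=\gamma_j(y)$.
Then $x\in Y_i$ and $y\in Y_j$.
The pairs $(x,\pi_i(x))$ and $(y,\pi_j(y))$ lie in $S$,
and $(\pi_i(x),\pi_j(y))$ lies in $R|Y$.
Thus $R=S\vee(R|Y)$.
The relation $R|Y$ is tail embeddable and contains $S|Y$,
so Theorem \ref{absorption} applies.
The last assertion follows from Lemma \ref{large}.
\end{proof}

Putting the pieces together gives the characterization.

\begin{thm}\label{main}
For a minimal \'etale equivalence relation $R$ on a Cantor set $X$,
the following are equivalent.
\begin{enumerate}
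\item[(1)] $R$ is affable.
\item[(2)] $R$ is orbit equivalent to a minimal $\Z$-action.
\item[(3)] $R$ has an invariant probability measure and
is an increasing union of compact subequivalence relations.
\item[(4)] $R$ has an invariant probability measure and
is an increasing union of equivalence relations which have finite classes
and are $\sigma$-compact in $X\times X$.
\item[(5)] $R$ has an invariant probability measure and is tail embeddable.
\end{enumerate}
If $R$ is an increasing union of open subequivalence relations
of finite dynamic asymptotic dimension,
then $R$ is affable if and only if it has an invariant probability measure.
\end{thm}
\begin{proof}
Conditions (1) and (2) are equivalent by Theorem \ref{GPS},
and (3), (4) and (5) are equivalent by Proposition \ref{equivalent}.
Condition (5) holds for AF relations and
is invariant under orbit equivalence, so (1) implies (5).
If (5) holds, then $R$ is topologically amenable by Lemma \ref{amenable},
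almost finite by Theorem \ref{ET}, and affable by Proposition \ref{onestep}.
The last assertion follows from Proposition \ref{dad}.
\end{proof}

We turn to group actions.
Let ${\cal C}$ be the class of countable groups $G$ having a series
$G=G_0\supset G_1\supset\dots\supset G_n=\{1\}$ of normal subgroups
in which each quotient $G_i/G_{i+1}$ is finite,
an increasing union of finite characteristic subgroups,
or torsion-free abelian of finite rank.
The top quotient $G_0/G_1$ is also allowed to be
the lamplighter group $\Z_2\wr\Z$, or a group whose finitely generated subgroups
have polynomial growth of uniformly bounded degree.
All these groups are amenable.
As shown in \cite{CJMST}, the class ${\cal C}$ contains
all virtually solvable groups of finite Pr\"ufer rank.
These include the virtually polycyclic groups and
the solvable subgroups of $GL_n(\Q)$, such as $BS(1,k)$.

We use two results of that paper.
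Free actions of groups in ${\cal C}$ on a Cantor set have
finite dynamic asymptotic dimension \cite[Theorem 1.3]{CJMST}.
A free Cantor action of a countable amenable group is almost finite
if its restriction to each finitely generated subgroup has
finite dynamic asymptotic dimension \cite[Theorem 1.4]{CJMST}.

\begin{cor}\label{groups}
Let $G$ be the union of an increasing sequence of groups in ${\cal C}$.
Every free minimal action of $G$ on a Cantor set
is orbit equivalent to a minimal $\Z$-action.
The same holds for every minimal action of a countable abelian group,
free or not.
Two such actions, possibly of different groups, are orbit equivalent
if and only if some homeomorphism carries
the invariant probability measures of one onto those of the other.
\end{cor}
\begin{proof}
The given subgroups of $G$ define open subrelations of
finite dynamic asymptotic dimension which increase to the orbit relation.
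So the orbit relation is tail embeddable by Proposition \ref{dad}.
It is almost finite by the second result quoted above,
because finite dimension passes to subgroups.
Now apply Proposition \ref{onestep} and Theorem \ref{GPS}.

For a minimal action of an abelian group,
the fixed point set of each element is closed and invariant,
so it is empty or all of $X$.
The quotient by the kernel therefore acts freely, with the same orbits.
This quotient is an increasing union of finitely generated abelian groups,
which belong to ${\cal C}$.
\end{proof}

The next application involves no group.
Austad and B\"onicke \cite{AB} proved that a principal ample groupoid
with local polynomial growth of degree at most $s$
has dynamic asymptotic dimension at most $\lfloor s\rfloor$.
We use this only for \'etale relations generated by
a symmetric compact open set $K\supset\Delta$
with $\sup_x\lvert K^n[x]\rvert=O(n^s)$.

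\begin{cor}\label{growth}
Let $R$ be a minimal \'etale equivalence relation on a Cantor set.
Suppose that for every compact $K\subset R$ there is $s$, depending on $K$,
such that $\sup_x\lvert K^n[x]\rvert=O(n^s)$.
Then $R$ is affable.
\end{cor}
\begin{proof}
Let $K_m\supset\Delta$ be symmetric compact open sets increasing to $R$.
By \cite{AB}, the open subrelation generated by $K_m$
has finite dynamic asymptotic dimension.
Fix $x\in X$.
By polynomial growth, for each $m$ there is $n$ such that $F_m=K_m^n[x]$
satisfies $\lvert K_m[F_m]\setminus F_m\rvert<\lvert F_m\rvert/m$.
Any limit point of the uniform measures on the $F_m$ is $R$-invariant.
Theorem \ref{main} now applies.
\end{proof}

The relation $R_{punc}$ of \cite{M1} is a special case.
A compact subset of $R_{punc}$ involves only translations of bounded length,
and the punctures of a tiling are uniformly separated,
so the growth is at most quadratic.
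The canonical subrelation $R_{AF}$ is large by \cite[Theorem 2.1]{P}.
Propositions \ref{dad} and \ref{onestep} therefore give an orbit equivalence
between $R_{punc}$ and $R_{AF}$ directly,
without the conditions (P1)--(P3) of \cite{M1}.

For an arbitrary countable amenable group an invariant measure always exists.
By Theorem \ref{main}, a free minimal Cantor action of such a group
is thus affable exactly when its orbit relation is
an increasing union of $\sigma$-compact relations with finite classes.
We do not know whether this always holds.
With ``Borel'' in place of ``$\sigma$-compact'',
it is Weiss's hyperfiniteness question (see \cite{CJMST}) for these actions.

\end{document}
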